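\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\hg}{\hat g}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\title[Gaussian fluctuations of SOS level lines]{Gaussian fluctuations of SOS level lines above a floor\\ via the tangent method}
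\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Above a hard floor, the low temperature $(2+1)$-dimensional Solid-On-Solid surface in a box of side $L$ is a stack of order $\log L$ plateaux. Caputo, Lubetzky, Martinelli, Sly and Toninelli showed that the boundary of a plateau follows the sides of the box and rounds off each corner along an arc of a Wulff shape. They conjectured that the fluctuations along these arcs are normal. We prove this conjecture. When each arc is parametrized by its slope, the rescaled fluctuations converge to standard Brownian bridges, independent across corners and heights. We also obtain Gaussian tails and a limit law for the Hausdorff distance from a level line to its limit shape, which is of order $L^{1/2}$ for the top lines, and a central limit theorem for the areas of the top plateaux. The Brownian limit holds for intermediate level lines as well, whose arcs have mesoscopic size. The proof adapts to a random surface the tangent method that Ganguly and Hegde developed for line ensembles.
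\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, main results, and ideas of proof}

A random interface that must stay above a floor moves away from it, to make room for its own downward fluctuations. The low temperature Solid-On-Solid (SOS) model is the standard setting in which to study this entropic repulsion for a crystal surface. In a box of side $L$, the surface climbs to a height of order $\log L$ through a sequence of nested plateaux.

Caputo, Lubetzky, Martinelli, Sly and Toninelli \cite{CLMST16} found the macroscopic shape of these plateaux. The boundary of each one runs along the four sides of the box and rounds off the four corners along arcs of a Wulff shape. They proved that the top line has fluctuations $L^{1/3+o(1)}$ along the sides. They left open even the exponent of the fluctuations along the arcs, and conjectured that these fluctuations are normal \cite[Section~1.2]{CLMST16}.

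This paper proves the conjecture and identifies the limit. Before setting up the model, we summarize the answer. Each arc carries a Brownian bridge, pinned at the two points where the arc is tangent to the box. The time of the bridge is the slope of the arc, and with this choice the limit does not depend on the temperature. Different arcs carry independent bridges.

The main idea comes from the work of Ganguly and Hegde \cite{GH} on upper tails of Gibbsian line ensembles. To control a curve that meets an obstacle tangentially, they prolong its expected trajectory beyond the point of tangency, pin the curve there, and resample. We use this device to separate one level line from the order $\log L$ lines that lie between it and the boundary.

\subsection{The SOS model and its level lines}

Let $\Lambda=\{1,\dots,L\}^2$ and $Q=[0,L+1]^2$. The energy of $\varphi:\Z^2\to\Z$ is $E(\varphi)=\sum_{x\sim y}|\varphi_x-\varphi_y|$. The SOS measure $\pi_L$ is proportional to $e^{-\beta E(\varphi)}$ on the nonnegative functions that vanish off $\Lambda$. We write $\hat\pi_D$ for the measure without a floor on the functions that vanish off $D$, and $\hat\pi$ for its infinite volume limit. Throughout, $\beta$ is fixed and larger than an absolute constant.

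The dual bonds separating $\{\varphi\ge h\}$ from $\{\varphi<h\}$ form the loops of height $h$, with the usual rule for splitting vertices of degree four. A loop is \emph{long} if its length is at least $(\log L)^2$. Put
\[
H=\Bigl\lfloor\frac{\log L}{4\beta}\Bigr\rfloor,\qquad c_\infty=\lim_{h\to\infty}e^{4\beta h}\hat\pi(\varphi_0\ge h),\qquad \lambda(L)=c_\infty(1-e^{-4\beta})Le^{-4\beta H}.
\]
By \cite{CLMST16}, there is typically exactly one long loop $\Gamma_h$ at each height $1\le h<H$, and none above $H$. A long loop $\Gamma_H$ is present if $\lambda(L)$ converges to a limit above a threshold $\lambda_c$, and absent if the limit is below $\lambda_c$. As $\beta\to\infty$ one has $c_\infty\to1$ and $\lambda_c\sim4\beta$. The \emph{plateau} $P_h$ is the set of sites enclosed by $\Gamma_h$. It is empty if there is no long loop.

Let $\tau$ be the surface tension of a step of height one in the model without a floor. It is a norm on $\mathbb R^2$, and we include the factor $\beta$ in it, so that a step with displacement $v$ has weight about $e^{-\tau(v)}$. Let $\tau_0=\tau(e_1)$, and let $K=\{p: p\cdot v\le\tau(v)\text{ for all }v\}$ be the Wulff shape.

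The floor enters through the free energy gained per site when the surface rises from $h-1$ to $h$. With $D_h$ a square of side $\lfloor e^{3\beta h}\rfloor$, define
\[
\kappa_h=\frac1{|D_h|}\log\frac{\hat\pi_{D_h}(\min\varphi\ge-h)}{\hat\pi_{D_h}(\min\varphi\ge-h+1)},\qquad R_h=\frac2{\kappa_h}.
\]
We show in Appendix~\ref{a.floor} that, as $h\to\infty$,
\begin{equation}\label{e.kappa}
\kappa_h=(1+o(1))\,c_\infty(1-e^{-4\beta})e^{-4\beta h}.
\end{equation}
In particular $R_h$ is of order $L$ when $H-h$ is bounded. The shape $\cS_h$ is the union of all translates of $\kappa_h^{-1}K$ contained in $Q$. Its boundary consists of four segments of $\partial Q$ and four \emph{arcs}.

\subsection{Main results}

Fix $\xi\in(0,1)$. A height $h=h(L)$ is \emph{admissible} if $\xi H\le h<H$, or if $h=H$ and $L$ runs through a sequence along which $\lambda(L)$ converges to a limit above $\lambda_c$.

Cut $Q$ into four equal squares $Q_1,\dots,Q_4$, with $Q_1$ at the origin. We use the diagonal coordinates
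\[
t=x_1-x_2,\qquad s=x_1+x_2.
\]
The two sides of $Q$ that meet at the origin lie on $s=|t|$. In $Q_1$ the boundary of $\cS_h$ is the graph $s=\hg_h(t)$ of a convex function. Its slope $\hg_h'$ increases from $-1$ to $1$ along the arc and equals $\pm1$ along the sides. In the following statement the coordinates are carried to the other three squares by reflection.

\begin{maintheorem}[Brownian bridge limit]\label{t.main}
Let $h_1,\dots,h_m$ be distinct admissible heights. One can couple $\pi_L$ with independent standard Brownian bridges $B_{i,j}$ on $[-1,1]$, for $i\le m$ and $j\le4$, so that for all $i$ and $j$, in probability as $L\to\infty$,
\[
\sup_{(t,s)\in\Gamma_{h_i}\cap Q_j}\Bigl|\frac{s-\hg_{h_i}(t)}{\sqrt{R_{h_i}}}-B_{i,j}\bigl(\hg_{h_i}'(t)\bigr)\Bigr|\longrightarrow0.
\]
\end{maintheorem}

The supremum covers the whole loop, including its overhangs and the neighbourhoods of the tangency points. Our second result is a tail bound for finite $L$. Here $d_{\mathcal H}$ is the Euclidean Hausdorff distance.

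\begin{maintheorem}[Gaussian tails]\label{t.tail}
There are $C,c>0$ such that, for all large $L$, all admissible $h$, and $1\le M\le\log L$,
\[
\pi_L\Bigl(d_{\mathcal H}(\Gamma_h,\partial\cS_h)>M\sqrt{R_h}\Bigr)\le Ce^{-cM^2}.
\]
\end{maintheorem}

Theorem~\ref{t.main} also gives the limit laws of two global observables.

\begin{maincorollary}\label{c.global}
Let $h$ be admissible, and let $B_1,\dots,B_4$ be independent standard Brownian bridges on $[-1,1]$. Then
\[
\kappa_h^{1/2}\,d_{\mathcal H}(\Gamma_h,\partial\cS_h)\ \Longrightarrow\ \max_{j\le4}\ \max_{|m|\le1}\frac{|B_j(m)|}{\sqrt{1+m^2}}.
\]
If $H-h$ is bounded, then $\kappa_h^{3/2}(|P_h|-|\cS_h|)$ converges in law to a centered Gaussian of variance $2(4\tau_0^2-|K|)$.
\end{maincorollary}

\begin{remark}
We do not claim that $\kappa_h$ can be replaced by the right side of \eqref{e.kappa} in the centering. A relative error of order $e^{-2\beta h}$ moves the arcs by a distance of order $\sqrt{R_h}$, and downward spikes on two adjacent sites should produce a correction of this size.
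\end{remark}

\begin{remark}
For $h<H$ there is no condition on $L$. We do not treat the line at height $H$ when $\lambda(L)\to\lambda_c$.
\end{remark}

\subsection{Predictions and previous work}

Bricmont, El Mellouki and Fr\"ohlich \cite{BEF} proved that the surface rises to a height of order $\log L$. The height was found up to an additive constant in \cite{CLMST14}, and the shape theorem is from \cite{CLMST16}. That theorem locates the arcs up to $o(L)$. It therefore does not resolve the arcs of the lines with $H-h\to\infty$.

Most later work concerns the sides. Caddeo, Kim and Lubetzky \cite{CKL} proved a lower bound of order $L^{1/3}$ there; see also the recent preprint \cite{123} on the $1{:}2{:}3$ scaling. The area-tilted Brownian line ensembles of \cite{CIW} were introduced as a model for this regime. Chen and Lubetzky \cite{CL25,CL26} obtained the limit law along the sides, and the limit shape, for the discrete Gaussian model.

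Three works are closer to our problem. Schonmann and Shlosman \cite{SS} found the same type of shape for the planar Ising model in a weak field with opposing boundary conditions, and argued that its fluctuations should be normal. Dobrushin and Hryniv \cite{DH} proved a central limit theorem for a single Ising interface with prescribed endpoints and prescribed area. Dembo, Lubetzky and Zeitouni \cite{DLZ} recently derived the limit law of a $(1+1)$-dimensional model for the corner of the SOS surface, made of finitely many area-tilted curves above a wedge.

The SOS surface has three further difficulties. The number of level lines diverges. They interact with each other and with the boundary through forces that may be attractive; see \cite{IST}. Finally, the area tilt is not part of the definition of the model. It has to be extracted from the floor, with relative error $o(L^{-1/2})$.

\subsection{Outline of the proof}

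\subsubsection{The tangent method}
The method goes back to Colomo and Sportiello \cite{CS} and Aggarwal \cite{Agg}. We use the version in \cite{GH}, which was brought to area-tilted Brownian lines in \cite{CG}. In \cite{GH} the top curve of a line ensemble follows a straight line until it meets a parabolic obstacle tangentially. A lower bound on the curve comes from deleting the obstacle. For an upper bound, the line is prolonged past the tangency point. There it is far above the obstacle, so a crude estimate places the curve below it. A bridge started from this pinning point avoids the obstacle with positive probability.

In our setting the obstacle is straight and the free trajectory is curved. The obstacle is a side of the box, thickened by the lower level lines. The free trajectory is the Wulff arc.

\subsubsection{From bounds to a limit law}
Write $R=R_h$. To bound $\Gamma_h$ from the direction of the corner, we delete the sides and the lower lines. We compare with a single step whose endpoints lie just outside the box, $\delta\sqrt R$ below the tangency points.

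For the opposite bound, we prolong the arc by $\eps R$ at both ends and lift it by $\delta\sqrt R$. The prolonged arc bends back into the plateau, so the macroscopic shape theorem pins $\Gamma_h$ below its endpoints. Near a tangency point, a single step following this arc fluctuates by only $\sqrt{\eps R}$. If $\sqrt\eps\ll\delta\ll1$, it avoids the obstacle with probability close to one. The two bounds then have the same limit law, which must be that of $\Gamma_h$. At no point do we estimate the interaction of two lines.

\subsubsection{Moving from curves to a surface}
A surface has small defects everywhere, so the boundary values of two surfaces are not ordered even when their level lines are. We handle this by disagreement percolation \cite{vdB}. We also need a central limit theorem for one step above a floor. For this we put the floor into a cluster expansion with truncated weights, as in \cite{Zah}. We then run Gallavotti's one-dimensional expansion \cite{Gal} in the diagonal direction, in which a whole arc can be treated at once.

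\subsection*{Organization of the paper}
Section~\ref{s.tools} collects the tools and proves the comparison lemma. Section~\ref{s.shape} locates each level line up to $o(R_h)$. Section~\ref{s.fluct} carries out the tangent argument and proves the main results. The expansions are in Appendices~\ref{a.floor} and~\ref{a.step}.

\begin{notation}
Distances and diameters are in the $\ell^\infty$ norm, except for $d_{\mathcal H}$. \emph{Connected} refers to nearest neighbours, and \emph{$*$-connected} also allows diagonal neighbours. The outer vertex boundary of $V$ is $\partial V$, and $\per(V)$ is the number of edges leaving $V$. A \emph{column} is the set of sites with a given value of $t$. We put $r=(\log L)^4$.

A probability is \emph{negligible} if it is at most $e^{-c(\log L)^2}$. An event holds \emph{w.h.p.}\ if its complement has negligible probability. The constants $C,c$ may depend on $\beta$, $\xi$ and other fixed parameters, but not on $L$ or $h$. Constants denoted $C_0$ are absolute.
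\end{notation}

\section{Level lines, monotonicity \& one-step estimates}\label{s.tools}

\subsection{Known results on the level lines}

We use the following parts of \cite[Theorems 1--3]{CLMST16}.

\begin{theorem}\label{t.input}
\begin{enumerate}[label=(\alph*)]
\item W.h.p.\ there is exactly one long loop at each height $1\le h<H$, at most one at height $H$, and none above $H$. Each has its higher side inside.
\item Suppose that $\lambda(L)\to\lambda_*>\lambda_c$, and let $\cS$ be the union of the translates of $(L/\lambda_*)K$ contained in $Q$. For each $\eps>0$, w.h.p.\ $P_H$ contains every site of $\cS$ that is at distance at least $\eps L$ from the arcs of $\cS$ and at least $L^{1/3+\eps}$ from $\partial Q$.
\end{enumerate}
\end{theorem}

A \emph{$k$-island} of a field $\varphi$ is a connected component of $\{\varphi\ge k\}$, and a \emph{$k$-pit} is a connected component of $\{\varphi<k\}$. These are \emph{small} if their diameter is at most $r$. If $P_H$ has diameter at most $r$, we treat it as empty. By (a), w.h.p.,
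\begin{equation}\label{e.small}
\text{for every $k\ge1$, all $k$-islands outside $P_k$ and all $k$-pits inside $P_k$ are small.}
\end{equation}

\subsection{Monotonicity and Peierls estimates}

A random field is \emph{Gibbs in $V$} if its law in $V$, given its values elsewhere, is the SOS measure with those boundary values. We will say whether the floor at $0$ is present. These measures satisfy the FKG inequality. They increase stochastically when the boundary values are raised, or when floors are added or raised; see \cite{CLMST14}.

The \emph{filling} of a finite island or pit is obtained by adding the finite $*$-components of its complement. The edge boundary of a filling is connected in the dual lattice. Hence at most $C_0^m$ fillings of perimeter $m$ contain a given site. Each boundary edge of a filled $k$-island has inner value at least $k$ and outer value less than $k$. Two filled islands, of any heights, are either nested, or disjoint and nonadjacent. The analogous facts hold for pits.

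\begin{lemma}\label{l.spike}
Let $D$ be finite with $*$-connected complement. For $x\ne y$ and $n\ge1$,
\[
\hat\pi_D(\varphi_x\ge n)\le2e^{-4\beta n},\qquad \hat\pi_D(\varphi_x\ge n,\ \varphi_y\ge n)\le e^{-5.6\beta n}.
\]
\end{lemma}

\begin{proof}
Let $A_1\supset\dots\supset A_n$ be the filled islands of heights $1,\dots,n$ at $x$. They lie in $D$. Subtracting $\sum_i\one_{A_i}$ lowers the energy by $\sum_i\per(A_i)$, so a given sequence has probability at most $\exp(-\beta\sum_i\per(A_i))$. If exactly $j$ of the sets differ from $\{x\}$, they are the first $j$, and each has perimeter at least $6$. The total is at most $\sum_j(C_0e^{-6\beta})^je^{-4\beta(n-j)}\le2e^{-4\beta n}$.

For the second bound, let $A_i$ be the union of the filled $i$-islands at $x$ and $y$. The same argument gives $(C_0e^{-6\beta})^n$.
\end{proof}

\begin{lemma}[Defects do not percolate]\label{l.perc}
Let $\varphi$ and $\psi$ be independent. Suppose that each is Gibbs, with or without a floor, in a set of diameter at most $L^2$. Fix $h\ge\xi H/2$. Consider the small $k$-islands of $\varphi$ and the small $k$-pits of $\psi$, with $|k-h|\le1$, whose fillings lie in the respective sets. W.h.p.\ they cover no path of diameter at least $r$.
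\end{lemma}

\begin{proof}
Let $A$ be a possible filling. Condition on $\varphi$ off $A$, and suppose that $\varphi<k$ on $\partial A$. Let $\mathcal E$ be the event that $\varphi\ge k$ on the inner boundary of $A$. Given $\mathcal E$, the field in $A$ is an SOS field with boundary value $k$ and some floors, so it dominates the field without floors. By Lemma~\ref{l.spike} and $|A|\le(r+1)^2$, it is at least $1$ throughout $A$ with conditional probability at least $1/2$. In that case we may lower it by one on $A$, which reduces the energy by $\per(A)$. Thus $\mathcal E$ has conditional probability at most $2e^{-\beta\per(A)}$. The same bound holds for pits, since raising is always allowed. These bounds multiply over disjoint nonadjacent sets.

Suppose a path of diameter at least $r$ is covered. Among the maximal fillings for each field we can then choose distinct sets $A_1,\dots,A_j$, with consecutive sets at distance at most one and total perimeter $m\ge r$. There are at most $L^5C_0^m$ such chains, counting the choices of fields and heights. Each has probability at most $(2e^{-\beta})^m$. Summing over $m\ge r$ proves the lemma.
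\end{proof}

\subsection{A single step in a tube}

The two statements in this subsection are proved in Appendix~\ref{a.step}.

\begin{lemma}\label{l.F}
There is an even, strictly convex, real analytic function $F$ on $(-0.7\beta,0.7\beta)$ such that the lower boundary of $K$ is $s=2F(t/2)$ for $|t|<1.4\beta$. The number $\theta_*=\tau_0/2$ satisfies $\theta_*\le\beta/2$, $F(\theta_*)=-\theta_*$ and $F'(\theta_*)=1$.
\end{lemma}

Fix $h$, write $R=R_h$, and put
\[
g(t)=R\bigl(\tau_0+F(t/R)\bigr).
\]
Then $g(t)\ge|t|$, with equality only at $t=\pm\theta_*R$. We have $\hg_h=g$ on $[-\theta_*R,\theta_*R]$ and $\hg_h(t)=|t|$ elsewhere. We use these formulas to define $\hg_h$ even if $\kappa_h^{-1}K$ does not fit in $Q$. For $|t|>\theta_*R$, the graph of $g$ is the prolonged arc.

The derivative of $g(t)$ in $R$ is $\tau_0+F(\theta)-\theta F'(\theta)$, where $\theta=t/R$. This is positive for $|\theta|<\theta_*$. Since $R_{h+1}/R_h\to e^{4\beta}$, we get
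\begin{equation}\label{e.sep}
\hg_{h+1}(t)-\hg_h(t)\ge cR_h\qquad\text{for }|t|\le\theta_*R_h.
\end{equation}
By scaling, the arcs of heights $h<h'$ are at distance at least $cR_{h'}$.

Next we describe the fields with which we compare $\pi_L$. Fix $\alpha_-<\alpha_+$ in $(-2\beta/3,2\beta/3)$, and let $I=[n_-,n_+]$ with integers $n_\pm=\alpha_\pm R+O(1)$. In the \emph{curved case}, let $G(t)$ be $g(t)$ plus an arbitrary constant. In the \emph{straight case}, let $G(t)$ be $t$ plus an arbitrary constant. Define the strip and the tubes
\[
\Sigma=\{x\in\Z^2:n_-<t<n_+\},\qquad T_a=\{x\in\Sigma:|s-G(t)|<aR\}.
\]

\begin{proposition}[Reference field]\label{p.ref}
Fix $\eta\in(0,1/100]$ and $\nu\in(0,1]$, and let $\xi H\le h\le H$. For large $L$ there are a random field $\psi$ and a continuous function $S$, determined by $\psi$ and constant on each side of $I$, with the following properties.
\begin{enumerate}[label=(\roman*)]
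\item The field $\psi$ is Gibbs in $T_{2\eta}$. In the curved case it has a floor, and $\psi\ge0$ everywhere. In the straight case it has no floor. Also $|S(n_\pm)-G(n_\pm)|\le\nu\sqrt R$.
\item W.h.p., $S$ is $r$-Lipschitz and there is a set $\cD\subset\Sigma$, whose $*$-components have diameter at most $r$, such that off $\cD$,
\[
\psi\in\{h-1,h\},\qquad \psi=h\ \text{ if }s>S(t)+r,\qquad \psi=h-1\ \text{ if }s<S(t)-r.
\]
\item For $1\le M\le R^{0.1}$, we have $\P(\sup_I|S-G|>M\sqrt R)\le Ce^{-cM^2}+e^{-c(\log L)^2}$.
\item Let $\sigma(\theta)=F'(\theta)$ in the curved case and $\sigma(\theta)=F''(\theta_*)\theta$ in the straight case. As $L\to\infty$ and then $\nu\to0$, the process $R^{-1/2}(S-G)(R\theta)$ converges weakly in $C[\alpha_-,\alpha_+]$ to $B(\sigma(\theta))$, where $B$ is a standard Brownian bridge on $[\sigma(\alpha_-),\sigma(\alpha_+)]$.
\end{enumerate}
\end{proposition}

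In particular, $\sup_I|S-G|\le R^{0.6}$ w.h.p.

\subsection{Comparison with a reference field}

We say that a site is \emph{above $S$} if $s>S(t)+r^3$, and \emph{below $S$} if $s<S(t)-r^3$. The \emph{collar} of $V\subset\Lambda$ is the set of sites of $\Lambda$ within distance $5r$ of $\partial V\cap\Lambda$. The next lemma plays the role of monotone resampling for line ensembles.

\begin{lemma}[Comparison]\label{l.comp}
Let $\varphi\sim\pi_L$, let $\psi$ be an independent reference field, and let $V\subset T_\eta\cap\Lambda$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $\psi$ is curved. Let $\cA$ be the event that each collar site is either outside $P_h$, or outside $P_{h+1}$ and above $S$. There is a coupling of the two laws in which, except with probability $\P(\cA^c)$ plus a negligible term, no site of $V$ that is outside the collar and below $S$ is adjacent to $\Gamma_h$.
\item Suppose $\partial V\subset\Lambda$. Let $\cA$ be the event that each collar site is either in $P_h$, or in $P_{h-1}$ and below $S$. Then the conclusion of (a) holds with ``above $S$'' in place of ``below $S$''.
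\end{enumerate}
For finitely many disjoint nonadjacent sets $V$, the couplings can be made simultaneously, with independent reference fields.
\end{lemma}

\begin{proof}
Call a site \emph{bad} if $\varphi>\psi$ there in case (a), or if $\varphi<\psi$ there in case (b). Reveal both fields off $V$. Then repeatedly reveal both fields at any site of $V$ adjacent to a revealed bad site. When this stops, the boundary values of the unrevealed set are ordered, and the two fields in this set are conditionally independent SOS fields. Replace them by a monotone coupling. Neither marginal law changes, and no unrevealed site is now bad. For several sets $V$ we do this independently in each, which also preserves the joint law of the reference fields.

We claim that, on $\cA$ and outside an event of negligible probability, the exploration stays within distance $r+1$ of $\partial V\cap\Lambda$. Each revealed bad site of $V$ is joined to $\partial V\cap\Lambda$ by a path of bad sites. Here we use, in case (a), that $\varphi=0\le\psi$ off $\Lambda$.

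In case (a), consider a bad collar site. If it is outside $P_h$, then $\varphi\ge h$ or $\psi<h-1$ there. If it is outside $P_{h+1}$ and above $S$, then $\varphi\ge h+1$ or $\psi<h$ there. By \eqref{e.small} and Proposition~\ref{p.ref}(ii), the site lies in a small island of $\varphi$ or a small pit of $\psi$. In case (b), a bad collar site in $P_h$ has $\varphi<h$ or $\psi\ge h+1$. One that is in $P_{h-1}$ and below $S$ has $\varphi<h-1$ or $\psi\ge h$. So it lies in a small pit of $\varphi$ or a small island of $\psi$. The fillings of these sets lie in $\Lambda$ for $\varphi$ and in $T_{2\eta}$ for $\psi$. Lemma~\ref{l.perc} proves the claim.

Now work with the coupled fields. Let $x\in V$ be outside the collar and adjacent to $\Gamma_h$. Following the two sides of $\Gamma_h$, we find two $*$-connected sets of diameter larger than $r$ within distance $r+2$ of $x$. The first lies in $\{\varphi\ge h\}$ and the second in $\{\varphi<h\}$. In case (a) we have $\psi\ge\varphi\ge h$ on the first set. If $x$ is below $S$, this contradicts Proposition~\ref{p.ref}(ii). In case (b) we argue in the same way with the second set.
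\end{proof}

\section{Limit shape}\label{s.shape}

In this section we locate $\Gamma_h$ up to $o(R_h)$. The first bound supplies the pinning points and controls the obstacle.

\begin{proposition}[Inner bound]\label{p.inner}
Fix $\eps>0$, and let $h$ be admissible. W.h.p.\ $P_h$ contains every site of $\cS_h$ that is at distance at least $\eps R_h$ from the arcs of $\cS_h$ and at least $R_h^{0.4}$ from $\partial Q$.
\end{proposition}

Since $\xi$ is arbitrary, the proposition also applies to $h-1$.

\begin{proof}
For $h=H$ this is Theorem~\ref{t.input}(b) combined with \eqref{e.kappa}. For $h<H$, let $L'=\lfloor e^{4\beta h+2\beta}\rfloor\le L$. The integer $H$ associated with $L'$ is $h$, and $\lambda(L')$ converges to $c_\infty(1-e^{-4\beta})e^{2\beta}>\lambda_c$. Moreover $L'/\lambda(L')\sim\kappa_h^{-1}$, and $\log L'\ge c\log L$.

Let $\Lambda'\subset\Lambda$ be a square of side $L'$. By monotonicity, we can couple $\varphi\sim\pi_L$ with a copy $\varphi'$ of $\pi_{L'}$ on $\Lambda'$ so that $\varphi\ge\varphi'$. The long loop of $\varphi'$ at height $h$ is then enclosed by a long loop of $\varphi$ at that height. W.h.p.\ this loop is $\Gamma_h$. So w.h.p.\ $P_h$ contains the set given by Theorem~\ref{t.input}(b) for $\Lambda'$.

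Take a union bound over all positions of $\Lambda'$. A site $x$ as in the statement is covered by the square $\Lambda'$ whose center is closest to $x$.
\end{proof}

For the opposite bound we slide a barrier, in the spirit of the droplet arguments of \cite{SS,CLMST16}.

\begin{proposition}[Outer bound]\label{p.outer}
Fix $\eps>0$. W.h.p., for all $\xi H\le h\le H$, every site of $P_h$ satisfies $s\ge\hg_h(t)-\eps R_h$.
\end{proposition}

\begin{proof}
We may take $\eps$ small. We argue by downward induction on $h$, starting from $P_{H+1}=\emptyset$. Put $n=\lfloor\theta_*R\rfloor$ and
\[
G_j=g-j\eps R/2,\qquad \Omega_j=\{x\in\Lambda:|t|\le n,\ s<G_j(t)\}.
\]
The set $\Omega_j$ is empty once $j$ exceeds a constant, and we want $P_h\cap\Omega_2=\emptyset$. It suffices to pass from $P_h\cap\Omega_{j+2}=\emptyset$ to $P_h\cap\Omega_{j+1}=\emptyset$, for each $j\ge1$.

Take the curved reference field on $[-n,n]$ with $G=G_j$, $\eta=2\eps$ and $\nu=1$. Let $V=T_\eta\cap\Lambda$. By \eqref{e.sep} and the bound at height $h+1$, the collar misses $P_{h+1}$. The bottom of the tube is the graph of $G_{j+4}$, so the collar sites near it lie in $\Omega_{j+2}$ and are outside $P_h$. The collar sites near the top of the tube are w.h.p.\ above $S$. So are those near its two ends, because there $s>|t|$ while $G_j(t)\le|t|-\eps R/2+O(r)$.

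Lemma~\ref{l.comp}(a) now shows that no site of $\Omega_{j+1}\setminus\Omega_{j+2}$ is adjacent to $\Gamma_h$. Since $|G_j'|\le1$, the set $\Omega_{j+1}$ is closed under decreasing $x_2$ within $\Lambda$. If it met $P_h$, it would therefore contain a site of $P_h$ adjacent to $\Gamma_h$. We have just excluded this.

Each height needs a bounded number of steps. The total failure probability is thus at most $C^He^{-c(\log L)^2}$, which is negligible.
\end{proof}

\section{Fluctuation estimates}\label{s.fluct}

Let $h$ be admissible, and put $R=R_h$, $n=\lfloor\theta_*R\rfloor$ and $\Gamma=\Gamma_h\cap Q_1$. The other corners are treated in the same way. The parameter $\delta>0$ is either fixed or lies in $[1,(\log L)^2]$. We fix a small $\eps>0$, and then take $\eta$ small in terms of $\eps$. In particular, the parts inside $\Lambda$ of the tubes below lie in $Q_1$ and in $\cS_{h-1}$, at distance at least $cR$ from all arcs of other heights.

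\subsection{Lower bound on the profile}

\begin{proposition}\label{p.lower}
Take the curved reference field on $[-n,n]$ with $G=g-\delta\sqrt R$ and $\nu\le\delta/2$. It can be coupled with $\pi_L$ so that, w.h.p.,
\[
s\ge S(t)-2r^3\qquad\text{for all }(t,s)\in\Gamma\text{ with }|t|\le\theta_*R.
\]
\end{proposition}

\begin{proof}
Let $V=T_\eta\cap\Lambda$. By Proposition~\ref{p.outer} and \eqref{e.sep}, w.h.p.\ the collar misses $P_{h+1}$, and its part near the bottom of the tube misses $P_h$. Its part near the top is w.h.p.\ above $S$. A collar site near an end of the tube has $s>|t|\ge n-10r$, while $S(t)\le n-\delta\sqrt R/2+O(r^2)$. So it is also above $S$. Thus the event $\cA$ of Lemma~\ref{l.comp}(a) holds w.h.p.

In the resulting coupling, consider a site of $P_h$ with $|t|\le n+2$ that is below $S$. It is not near an end or the top of the tube, as we just saw. It satisfies $s\ge g(t)-\eta R/2$ by Proposition~\ref{p.outer}. Hence it lies in $V$ and outside the collar, and is not adjacent to $\Gamma_h$. Every bond of $\Gamma_h$ is adjacent to a site of $P_h$, and $S$ is $r$-Lipschitz, so the claim follows.
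\end{proof}

\subsection{Upper bound on the profile}

Here we prolong the arc beyond its tangency points.

\begin{proposition}\label{p.upper}
Let $n'=\lfloor(\theta_*+\eps)R\rfloor$, and take the curved reference field on $[-n',n']$ with $G=g+\delta\sqrt R$. Let
\[
\cB=\bigl\{S(t)>|t|+4R^{0.4}\text{ for all }|t|\le n'\bigr\}.
\]
There is a coupling with $\pi_L$ in which, except with probability $2\P(\cB^c)$ plus a negligible term,
\[
s\le S(t)+2r^3\qquad\text{for all }(t,s)\in\Gamma\text{ with }|t|\le(\theta_*+\eps/2)R.
\]
\end{proposition}

\begin{proof}
By strict convexity we may assume that $g(n')>n'+3\eta R$. Let
\[
V=\{x\in T_\eta:s>|t|+3R^{0.4}\}.
\]
The top and both ends of $T_\eta$ lie in $\cS_h$, at distance at least $cR$ from its boundary. By Proposition~\ref{p.inner}, the collar sites near them are w.h.p.\ in $P_h$. This is the pinning.

The other collar sites are near the bottom of the tube or near the curve $s=|t|+3R^{0.4}$. By Proposition~\ref{p.inner} at height $h-1$, they are w.h.p.\ in $P_{h-1}$. They are below $S$ if $\cB$ holds and $\sup_I|S-G|\le R^{0.6}$. So Lemma~\ref{l.comp}(b) applies, and $\P(\cA^c)$ is at most $\P(\cB^c)$ plus a negligible term.

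Suppose that the coupled reference field also satisfies $\cB$. Consider a site adjacent to $\Gamma$ with $|t|\le(\theta_*+\eps/2)R+1$. By Proposition~\ref{p.inner}, it has $s\le g(t)+\eta R/2$. If it were above $S$, it would lie in $V$ and outside the collar. The coupling excludes this.
\end{proof}

\subsection{Control along the sides}

Proposition~\ref{p.inner} leaves a gap of length $\eps R$ next to each tangency point. We close it with a straight reference field. Let $p(\delta)$ be the probability that $\Gamma$ has a point with $|t-n|\le20r$ and $s>t+\delta\sqrt R/4$.

\begin{proposition}\label{p.flat}
Take the straight reference field on $I=[n,n+\lfloor\eps R\rfloor]$ with $G(t)=t+\delta\sqrt R$. Up to a negligible term,
\[
\pi_L\bigl(\Gamma\text{ has a point with }t\ge n,\ s>t+2\delta\sqrt R\bigr)\le2p(\delta)+2\P\bigl(\sup\nolimits_I|S-G|>\delta\sqrt R/4\bigr).
\]
The same holds on the side $t\le-n$.
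\end{proposition}

\begin{proof}
Let $V=\{x\in T_\eta:s>t+3R^{0.4}\}$. We work off the two events whose probabilities appear on the right, both before and after coupling.

A collar site with $s\le t+\delta\sqrt R/2$ is below $S$, and it is in $P_{h-1}$ by Proposition~\ref{p.inner}. Every other collar site is in $P_h$. Near the top and the right end of the tube, this is Proposition~\ref{p.inner}. Near the left end, the site is joined to the top of the tube by a segment of constant $t$ that misses $\Gamma$.

Lemma~\ref{l.comp}(b) gives the desired bound for $t\in I$, except within $15r$ of the endpoints of $I$. Near the left endpoint the bound holds by the definition of $p(\delta)$. Near and beyond the right endpoint it holds by Proposition~\ref{p.inner}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t.tail}]
We may assume that $M\ge2$. Fix $\eps$, and take $\nu=1$ and $\delta=M$. Since $g(t)\ge|t|$, the event $\cB$ holds whenever $\sup_I|S-G|\le M\sqrt R/2$. By Propositions~\ref{p.lower}, \ref{p.upper} and~\ref{p.ref}(iii), with probability at least $1-Ce^{-cM^2}$,
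\[
|s-\hg_h(t)|\le3M\sqrt R\qquad\text{for all }(t,s)\in\Gamma\text{ with }|t|\le n+20r.
\]
In particular $p(16M)\le Ce^{-cM^2}$. Proposition~\ref{p.flat} with $\delta=16M$ extends the bound to all of $\Gamma$, with $32M$ in place of $3M$.

So $\Gamma_h$ lies within distance $CM\sqrt R$ of $\partial\cS_h$. It surrounds the center of $Q$ by Proposition~\ref{p.inner}, so it also passes within distance $CM\sqrt R$ of every point of $\partial\cS_h$. Adjusting the constants completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We take limits in the order $L\to\infty$, $\nu\to0$, $\eps\to0$, $\delta\to0$.

First we check that $\P(\cB)\to1$. For $|t|\le(\theta_*-\eps)R$ we have $g(t)-|t|\ge cR$, so the required inequality holds there w.h.p. On the two remaining intervals it suffices that $S-G>-\delta\sqrt R/2$. By Proposition~\ref{p.ref}(iv), the limiting probability of this event is the probability that a Brownian bridge exceeds $-\delta/2$ within time $F'(\theta_*+\eps)-F'(\theta_*-\eps)$ of both its endpoints. This tends to $1$ as $\eps\to0$.

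For $|\theta|\le\theta_*$, let $X^-(\theta)$ and $X^+(\theta)$ be the minimum and maximum of $R^{-1/2}(s-g(t))$ over the points of $\Gamma$ with $t=\theta R$. We regard $X^\pm$ as vectors indexed by the $4m$ arcs. The sets $V$ used for different arcs are disjoint and nonadjacent. Hence each of Propositions~\ref{p.lower} and~\ref{p.upper} applies to all the arcs at once, with independent reference fields.

In both propositions, the process $R^{-1/2}(S-g)(R\theta)$ on $[-\theta_*,\theta_*]$ converges in our iterated limit to $B(F'(\theta))$, where $B$ is a standard bridge on $[-1,1]$. Let $\delta$, $\eps$ and $\nu$ tend to zero slowly with $L$, and glue the two couplings along $\varphi$. We obtain continuous vector-valued processes $Y^\pm$ such that, with probability tending to one,
\[
Y^--o(1)\le X^-\le X^+\le Y^++o(1).
\]
Each of $Y^-$ and $Y^+$ converges in law to $(B_{i,j}\circ F')_{i,j}$, with independent bridges.

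The pair $(Y^-,Y^+)$ is tight. In any subsequential limit its two components are ordered and have the same law, so they are equal. Thus $\sup|X^\pm-Y^-|\to0$ in probability. Since $\hg_h'(\theta R)=F'(\theta)$, Skorokhod's representation gives the required coupling on the arcs.

It remains to treat $|t|\ge\theta_*R$, where $B_{i,j}(\hg_h'(t))=0$ and $s\ge\hg_h(t)$. Proposition~\ref{p.upper} covers the range $|t-n|\le20r$, and the limiting process vanishes at $\theta_*$. Therefore $p(\delta)\to0$ for every fixed $\delta>0$. By Proposition~\ref{p.ref}(iv), the other term in Proposition~\ref{p.flat} tends to zero as $L\to\infty$, $\nu\to0$ and $\eps\to0$. So the supremum of $R^{-1/2}(s-|t|)$ over this part of $\Gamma$ tends to zero in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.global}]
The coordinates $(t,s)/\sqrt2$ are orthonormal. At a point of slope $m$, a displacement $\sqrt R\,B(m)$ in $s$ therefore has normal component $\kappa_h^{-1/2}B(m)/\sqrt{1+m^2}$. The slope changes by $o(1)$ over distances $O(\sqrt R)$. This proves the first claim.

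If $H-h$ is bounded, then $L=O(R)$, and Theorem~\ref{t.main} gives
\[
R^{-3/2}(|P_h|-|\cS_h|)\ \Longrightarrow\ -\frac12\sum_{j=1}^4\int_{-\theta_*}^{\theta_*}B_j(F'(\theta))\,d\theta.
\]
Integrating by parts and using that $F''$ is even, we find that each integral has variance
\[
\int_{-\theta_*}^{\theta_*}\theta^2F''(\theta)\,d\theta=2\int_{-\theta_*}^{\theta_*}\bigl(\tau_0+F(\theta)-|\theta|\bigr)\,d\theta=\frac{4\tau_0^2-|K|}4.
\]
The last equality computes the area between $K$ and a corner of the square $[-\tau_0,\tau_0]^2$. Since $R^3=8\kappa_h^{-3}$, the second claim follows.
\end{proof}

\appendix

\section{Cluster expansion with a floor}\label{a.floor}

Put $N=e^{4\beta h}$ and $b=\beta/100$, and assume that $h$ is large. Let $D$ be finite with $*$-connected complement. For $0\le k\le\infty$, let $Z_k(D)$ be the sum of $e^{-\beta E(\varphi)}$ over functions $\varphi\ge-k$ supported in $D$. Put $q_k=Z_k/Z_\infty$. By the FKG inequality and Lemma~\ref{l.spike},
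\begin{equation}\label{e.q}
\bigl(1-2e^{-4\beta(k+1)}\bigr)^{|D|}\le q_k(D)\le1.
\end{equation}

A \emph{plaquette} is a $2\times2$ block of sites, identified with the dual vertex at its center. The \emph{gradient graph} of $w:\Z^2\to\Z$ consists of the dual bonds across which $w$ changes. Let $\bar w$ be the union of its plaquettes. An \emph{excitation} is a nonzero finitely supported function with a connected gradient graph. Excitations are the analogue of Dobrushin's walls, and of the disagreement polymers of \cite{CL25}. Two excitations are \emph{compatible} if their gradient graphs have no common vertex.

Every function supported in $D$ is uniquely a sum of compatible excitations supported in $D$, one for each component of its gradient graph. The energies add. At most $C_0^m$ excitations of energy $m$ have a given plaquette in their gradient graph.

\begin{lemma}\label{l.floor}
For $k\in\{h-1,h,\infty\}$ there are translation invariant functions $\Phi_k$ on the finite $*$-connected sets such that
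\begin{equation}\label{e.Phi}
\sum_{A\ni0}\Bigl(|\Phi_k(A)|+N^{0.9}|\Phi_k(A)-\Phi_\infty(A)|\Bigr)e^{b(1+\diam A)}\le1.
\end{equation}
Moreover, $\log Z_k(D)=\sum_{A\subset D}\Phi_k(A)$ if $k=\infty$, or if $D$ has at most $N/10$ sites in each column.
\end{lemma}

\begin{proof}
If $w$ and $w'$ are compatible, then $w$ is constant on $\bar w'$. We say that $w'$ is \emph{inside} $w$ if this constant is nonzero. In that case $w'$ is supported in one $*$-component $D'$ of $\supp w\setminus\bar w$. Each such component has $*$-connected complement, and $w$ takes a constant value $w(D')$ on it. Call an excitation of a compatible family \emph{outermost} if it is inside no other. The supports of two outermost excitations are disjoint and not $*$-adjacent. Define
\[
\varrho_k(w)=\one_{\{w\ge-k\}}\prod_{D'}\frac{q_{k+w(D')}(D')}{q_k(D')},\qquad z_k(w)=e^{-\beta E(w)}\varrho_k(w).
\]
Summing over everything inside the outermost excitations gives
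\[
Z_k(D)=\sum_{\text{outermost families}}\ \prod_w\Bigl(z_k(w)\prod_{D'}Z_k(D')\Bigr).
\]
By induction on $|D|$, it follows that $Z_k(D)$ is the partition function of compatible excitations with activities $z_k$. The outermost excitations have the same law in this polymer model as in the SOS measure. In particular,
\begin{equation}\label{e.outermost}
\P(w\text{ is an outermost excitation})\le z_k(w).
\end{equation}

Let $a=|\supp w|$ and $d=-\min w$. For $k\ge h-1$, the bounds \eqref{e.q} give
$1-2ae^{4\beta d}/N\le\varrho_k(w)\le e^{3a/N}$. Since also $\varrho_k\ge0$,
\begin{equation}\label{e.rho}
\varrho_k(w)\le e^{3a/N},\qquad |\varrho_k(w)-1|\le3aN^{-0.9}e^{3.6\beta d+3a/N}.
\end{equation}

For $k<\infty$, set $z_k(w)$ to zero if $a>NE(w)/10$. The support of $w$ meets at most $E(w)$ columns, so this changes nothing in the domains of the statement. We have $4d\le E(w)$ and $a\le E(w)^2$. In particular, a discarded excitation has $E(w)>N/10$. Hence the truncated activities satisfy
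\[
z_k(w)\le e^{-(\beta-1)E(w)},\qquad N^{0.9}|z_k(w)-z_\infty(w)|\le e^{-\beta E(w)/20}.
\]
The Koteck\'y--Preiss criterion \cite{KP} thus holds for the activities $z_\infty+\zeta N^{0.9}(z_k-z_\infty)$, uniformly in complex $|\zeta|\le1$. Group the clusters according to the union $A$ of their supports. The resulting coefficients are analytic in $\zeta$, and the sum over $A\ni0$ of their absolute values, weighted by $e^{b(1+\diam A)}$, is at most $1/3$. The values $\zeta=0$ and $\zeta=N^{-0.9}$ give $\Phi_\infty$ and $\Phi_k$. The Schwarz lemma yields \eqref{e.Phi}.
\end{proof}

\begin{proof}[Proof of \eqref{e.kappa}]
Put $f_k=\sum_{A\ni0}\Phi_k(A)/|A|$. For $k\in\{h-1,h\}$ and a square $D$ of side $M\le N/10$, Lemma~\ref{l.floor} gives
\begin{equation}\label{e.square}
\log q_k(D)=M^2(f_k-f_\infty)+O(MN^{-0.9}).
\end{equation}
With $M=\lfloor N^{3/4}\rfloor$ we obtain
\begin{equation}\label{e.ff}
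f_h-f_{h-1}=\kappa_h+O(N^{-1.65}).
\end{equation}

Now take $M=\lfloor N^{0.15}\rfloor$. The one-site marginals of $\hat\pi_D$ approach those of $\hat\pi$ exponentially fast in the distance to $D^c$; see \cite{BW}. By inclusion--exclusion and Lemma~\ref{l.spike},
\[
1-q_k(D)=\sum_{x\in D}\hat\pi_D(\varphi_x>k)+O(M^4N^{-1.4})=(1+o(1))M^2c_\infty e^{-4\beta(k+1)}.
\]
The error in \eqref{e.square} is $o(M^2/N)$. Hence $f_\infty-f_k\sim c_\infty e^{-4\beta(k+1)}$, and \eqref{e.ff} gives \eqref{e.kappa}.
\end{proof}

\section{Proofs of the one-step estimates}\label{a.step}

\subsection{Steps and their weights}

Fix an integer $y_-$ within distance one of $G(n_-)$ such that $n_-+y_-$ is odd. A \emph{step} is a function $\omega:\Z^2\to\Z$ with a connected gradient graph and the following boundary behavior. It equals $\one_{\{s>y_-\}}$ for $t\le n_-$. It equals $\one_{\{s>y_+\}}$ for $t\ge n_+$, for some $y_+$ with $n_++y_+$ odd. In $\Sigma$ it equals $1$ for large $s$ and $0$ for large $-s$.

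For $n_-\le u<n_+$, \emph{slab $u$} is the set of edges between columns $u$ and $u+1$. It is a zigzag path along which $\omega$ goes from $0$ to $1$. Let $E_u$ be the energy of $\omega$ in slab $u$, and put $E(\omega)=\sum_uE_u$. Let $M_u$ be the energy of $\one_{\{\omega\ge1\}}$ in slab $u$. The slab is \emph{regular} if $E_u=1$. Otherwise $E_u\ge3$. A \emph{run} is a maximal interval of irregular slabs.

For any $y$ with $u+y$ odd, define
\[
S(u)=y+2\,\#\{t=u,\ s>y,\ \omega\le0\}-2\,\#\{t=u,\ s<y,\ \omega\ge1\}.
\]
This does not depend on $y$, and $S(n_\pm)=y_\pm$. We interpolate $S$ linearly and put $X_u=S(u+1)-S(u)$. Along slab $u$, the function $\one_{\{\omega\ge1\}}$ is an alternating sum of $M_u$ indicators of half-lines. Each contributes $\pm1$ to $X_u$, so
\begin{equation}\label{e.X}
|X_u|\le M_u\le E_u.
\end{equation}

In the curved case, let $k(x)=h$ if $\omega_x\ge1$, and $k(x)=h-1$ otherwise. Put
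\[
\Phi^\omega(A)=\frac1{|A|}\sum_{x\in A}\Phi_{k(x)}(A),\qquad \varrho(\omega)=\one_{\{h-1+\omega\ge0\}}\prod_D\frac{q_{h-1+\omega(D)}(D)}{q_{k(D)}(D)}.
\]
Here $D$ runs over the $*$-components of $O\setminus\bar\omega$, where $O=\{x:\omega_x\notin\{0,1\}\}$. We set $\varrho(\omega)=0$ if some column contains more than $N/10$ sites of $O$. In the straight case, put $\Phi^\omega=\Phi_\infty$ and $\varrho=1$.

Both slabs next to a site of $O$ are irregular, so $\varrho$ factorizes over the runs. Apart from the truncation, each factor satisfies \eqref{e.rho}. Here $a$ is the number of sites of $O$ in the run and $d$ is the maximum of $-\omega$ there. Also $4d\le\sum(E_u-M_u)$, with the sum taken over the run.

For a sequence $\boldsymbol\theta=(\theta_u)$ define
\[
W(\omega)=e^{-\beta E(\omega)}\varrho(\omega)\exp\Bigl(-\sum_{A\subset\Sigma,\ A\cap\bar\omega\ne\emptyset}\Phi^\omega(A)\Bigr),\qquad \Xi(\boldsymbol\theta)=\sum_\omega W(\omega)e^{\sum_u\theta_uX_u}.
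\]
The last sum includes all values of $y_+$. For real $\boldsymbol\theta$, let $\Q$ be the associated probability measure on steps.

\subsection{The one-dimensional expansion}

\begin{lemma}\label{l.1d}
For complex $\boldsymbol\theta$ with $|\operatorname{Re}\theta_u|<0.7\beta$ and $|\operatorname{Im}\theta_u|<1$,
\[
\log\Xi(\boldsymbol\theta)=\sum_u\log(2e^{-\beta}\cosh\theta_u)+\sum_J\vartheta_J(\boldsymbol\theta),
\]
where $J$ runs over intervals of slabs. The function $\vartheta_J$ is analytic, depends only on $(\theta_u)_{u\in J}$, and satisfies $|\vartheta_J|\le e^{-b|J|/10}$. If $J$ contains neither the first nor the last slab, then $\vartheta_J$ is translation invariant and does not depend on the strip. Its curved and straight versions differ by at most $CN^{-0.9}e^{-b|J|/10}$.

For real $\boldsymbol\theta$, the energy $E^{(u)}$ of the run containing slab $u$ satisfies $\Q[e^{E^{(u)}}]\le C$.
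\end{lemma}

\begin{proof}
Expand the exponential in $W$ as a sum, over families of sets $A$, of $\prod_A(e^{-\Phi^\omega(A)}-1)$. A chosen set $A$ \emph{covers} the slabs between columns $\min_At-2$ and $\max_At+2$. There are at most $4(1+\diam A)$ of these. The factor of $A$ depends only on the gradients in them. Call a slab \emph{busy} if it is irregular or covered.

A regular slab contains a single bond of the gradient graph, whose removal disconnects the graph. Thus $\omega$ is a free concatenation of connected pieces, one for each maximal interval of busy slabs and one for each other slab. The weight factorizes over the pieces. A slab that is not busy has $X_u=\pm1$, and contributes $2e^{-\beta}\cosh\theta_u$. After division by $\prod_u2e^{-\beta}\cosh\theta_u$, the sum $\Xi$ becomes the partition function of a gas of disjoint nonadjacent intervals $J$, with certain activities $\zeta_J$.

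Consider a piece on $J$ with energy $|J|+m$. There are at most $C_0^{|J|+m}$ such pieces with a given starting vertex. Since $|2\cosh\theta_u|\ge e^{|\operatorname{Re}\theta_u|}/2$, the bound \eqref{e.X} gives
\begin{equation}\label{e.slab}
\Bigl|\frac{e^{-\beta E_u+\theta_uX_u}}{2e^{-\beta}\cosh\theta_u}\Bigr|\le2e^{-\beta(E_u-M_u)}e^{-0.3\beta(M_u-1)}.
\end{equation}
The factor of $\varrho$ belonging to the piece is at most $e^{|J|}$. At least $|J|-m$ slabs are regular and must be covered. By \eqref{e.Phi}, the families that cover them contribute at most $C_0^{|J|+m}e^{-b(|J|-m)/4}$. Therefore
\[
|\zeta_J|\le\sum_{m\ge0}C_0^{|J|+m}e^{-\beta m/10}e^{-b(|J|-m)/4}\le e^{-b|J|/5}.
\]

The same final bound holds for $N^{0.9}$ times the difference of the curved and straight activities. For the factors of the sets $A$, this follows from \eqref{e.Phi} by telescoping. For $\varrho$ we use \eqref{e.rho}. There $a\le(|J|+m)^2$, and $e^{3.6\beta d}\le\prod_ue^{0.9\beta(E_u-M_u)}$ is absorbed by \eqref{e.slab}, leaving $e^{-\beta m/10}$. A piece removed by the truncation has $m\ge N/10$.

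The assertions about $\vartheta_J$ now follow from \cite{KP} and the Schwarz lemma, as in Lemma~\ref{l.floor}. Finally, inserting $e^{E^{(u)}}$ into $\Xi$ changes only the activities of intervals containing $u$. It multiplies the weight of a piece by at most $e^{|J|+m}$, so the bound on $\zeta_J$ persists. Thus $\log\Xi$ changes by $O(1)$.
\end{proof}

Using the translation invariant coefficients of the straight case, define
\[
F(\theta)=\log(2e^{-\beta}\cosh\theta)+\sum_{j\ge1}\vartheta_{\{1,\dots,j\}}(\theta,\dots,\theta).
\]

\begin{proof}[Proof of Lemma~\ref{l.F}]
The function $F$ is analytic and negative on $(-0.7\beta,0.7\beta)$. It is the limit of $(n_+-n_-)^{-1}\log\Xi(\theta,\dots,\theta)$ in the straight case, so it is even and convex. By Cauchy's estimate $F''(0)>1/2$. An analytic convex function that is not affine is strictly convex.

To identify $F$, we recall why the surface tension does not depend on the domain used to define it. Rotating gradients turns height functions into integer flows on the dual graph. By Fourier inversion, the ratio of the partition functions with and without a step from $v$ to $v'$ is the correlation $\langle\cos(\alpha_v-\alpha_{v'})\rangle$ in a plane rotator model with free boundary conditions. Its edge weight is
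\[
\sum_{j\in\Z}e^{-\beta|j|}e^{ij\alpha}=\mathrm{const}\cdot\exp\Bigl(2\sum_{j\ge1}\frac{e^{-\beta j}}j\cos j\alpha\Bigr).
\]
By Ginibre's inequality \cite{Gin}, the correlation increases with the graph. It is also supermultiplicative. Indeed, fix the angle at an intermediate vertex to be zero. Ginibre's inequality gives $\langle\cos\alpha_v\cos\alpha_{v'}\rangle\ge\langle\cos\alpha_v\rangle\langle\cos\alpha_{v'}\rangle$. Given their absolute values, the signs of the angles form an Ising ferromagnet, so $\langle\sin\alpha_v\sin\alpha_{v'}\rangle\ge0$.

Hence the correlation in the plane has an exponential decay rate $\tau$, and is at most $e^{-\tau(v'-v)}$. Chaining correlations in large fixed boxes along a segment gives the same rate in any box or strip that the segment crosses transversally. So $\tau$ is the surface tension. Restricting the graph to a line shows that $\tau_0\le\beta$.

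In the straight case, the sum of $W(\omega)$ over steps with a given $y_+$ is this correlation for the strip $\Sigma$, by Lemma~\ref{l.floor}. Writing the argument of $\tau$ in the coordinates $(t,s)$, we get by Laplace's method
\[
F(\theta)=\sup_m\bigl(\theta m-\tau(1,m)\bigr).
\]
The tails of the sum over $y_+$ are controlled because $F$ is finite in a neighbourhood of $\theta$.

Since $p\cdot v=\frac12(t(p)t(v)+s(p)s(v))$, a point with $|s|<1.4\beta$ lies in $K$ exactly when $|t|\le-2F(s/2)$. The set $K$ is symmetric under exchanging $t$ and $s$, which gives the formula for its lower boundary. Finally, by symmetry, the line $x_2=-\tau_0$ supports $K$ at the point $x=(0,-\tau_0)$. In our coordinates this line is $s=t-2\tau_0$, and the point is $(t,s)=(\tau_0,-\tau_0)$. Thus $F(\theta_*)=-\theta_*$ and $F'(\theta_*)=1$.
\end{proof}

\subsection{Construction of the reference field}

\begin{proof}[Proof of Proposition~\ref{p.ref}]
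\emph{Step 1: the law of the step.}
Let $U=T_{4\eta}$. By \eqref{e.kappa}, it has at most $N/10$ sites in each column. Fix $y_+$ with $|y_+-G(n_+)|\le\nu\sqrt R$. Consider the SOS measure in $U$, with a floor only in the curved case. Its boundary values are $h$ above the tube, $h-1$ below it, and $h-1+\one_{\{s>y_\pm\}}$ beyond its two ends.

The gradient graph of a configuration has exactly one infinite component. So the configuration is the sum of $h-1$, a step $\omega$, and a function supported in $U\setminus\bar\omega$. In the curved case, the total weight of the configurations with step $\omega$ is
\[
e^{-\beta E(\omega)}\one_{\{h-1+\omega\ge0\}}\prod_DZ_{h-1+\omega(D)}(D),
\]
where $D$ runs over the $*$-components of $U\setminus\bar\omega$. By Lemma~\ref{l.floor}, this equals
\begin{equation}\label{e.weight}
e^{-\beta E(\omega)}\varrho(\omega)\exp\Bigl(\sum_{x\in U}\ \sum_{x\in A\subset U}\frac{\Phi_{k(x)}(A)}{|A|}-\sum_{A\subset U,\ A\cap\bar\omega\ne\emptyset}\Phi^\omega(A)\Bigr).
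\end{equation}

Call $\omega$ \emph{confined} if $\bar\omega\cap\Sigma\subset T_{3\eta}$. For confined steps, $k(x)$ is fixed off $T_{3\eta}$. In all terms that depend on $\omega$, we may then replace $A\subset U$ by $A\subset\Sigma$, at a total cost of $O(e^{-cR})$. For $x$ in column $u$, put
\[
\kappa(u)=\sum_{x\in A\subset\Sigma}\frac{\Phi_h(A)-\Phi_{h-1}(A)}{|A|}=\kappa_h+O\bigl(N^{-1.65}+N^{-0.9}e^{-d_u}\bigr).
\]
Here $d_u$ is the distance from $u$ to $\{n_-,n_+\}$, and we used \eqref{e.Phi} and \eqref{e.ff}. The number of sites of $T_{3\eta}$ in column $u$ with $\omega\ge1$ is a constant minus $S(u)/2$. So on confined steps \eqref{e.weight} is proportional to
\[
\bigl(1+O(e^{-cR})\bigr)\,W(\omega)\exp\Bigl(-\frac12\sum_{n_-<u<n_+}\kappa(u)S(u)\Bigr).
\]

Define $\theta_{n_-}=n_-/R$ and $\theta_u-\theta_{u-1}=\kappa(u)/2$. Then
\begin{equation}\label{e.theta}
\theta_u=u/R+O(N^{-0.65}),\qquad |\theta_u-\theta_{u-1}|\le CN^{-0.9}.
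\end{equation}
Summation by parts shows that, for fixed $y_\pm$, the last exponential is proportional to $\exp(\sum_u\theta_uX_u)$. Thus, given $y_+$ and confinement, the law of the step agrees with that under $\Q$ up to a factor $1+O(e^{-cR})$. In the straight case the same holds with $\theta_u\equiv\theta_*$.

\smallskip
\emph{Step 2: estimates under $\Q$.}
The joint cumulants of the $X_u$ are the derivatives of $\log\Xi$. Lemma~\ref{l.1d}, Cauchy's estimates and the slow variation of $\theta_u$ give
\begin{align*}
\Q[X_u]&=F'(\theta_u)+O(N^{-0.9}+e^{-d_u}),\\
\sum_v\Cov(X_u,X_v)&=F''(\theta_u)+O(N^{-0.9}+e^{-d_u}).
\end{align*}
The second and third derivatives of $\log\Xi$ decay exponentially in the diameter of their set of indices. This is uniform over real sequences within distance one of $\boldsymbol\theta$. We draw three conclusions.

First, $\Q[S(u)]=G(u)+O(N^{0.35})$, by \eqref{e.theta} in the curved case and by $F'(\theta_*)=1$ in the straight case.

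Second, Taylor's formula shows that, for every piecewise constant function $f$,
\[
\log\Q\Bigl[\exp\Bigl(R^{-1/2}\sum_uf(u/R)(X_u-\Q[X_u])\Bigr)\Bigr]\longrightarrow\frac12\int_{\alpha_-}^{\alpha_+}f^2\,d\sigma.
\]

Third, if $\Delta$ is a centered increment of $S$ over $\ell$ slabs, then $\Q[e^{a\Delta}]\le e^{Ca^2\ell}$ for $|a|\le1$. Hence $\Q[\Delta^4]\le C\ell^2$, which gives tightness. So $R^{-1/2}(S-G)(R\theta)$ converges to a Brownian motion evaluated at $\sigma(\theta)-\sigma(\alpha_-)$. We also get $\Q(|\Delta|>x)\le2\exp(-c\min(x^2/\ell,x))$. Apply this to the dyadic intervals of length of order $2^{-j}R$, with $x=cM\sqrt R\,2^{-j/4}$, and sum. This yields
\[
\Q\bigl(\sup\nolimits_I|S-G|>M\sqrt R\bigr)\le Ce^{-cM^2},\qquad 1\le M\le R^{0.1}.
\]

By the last part of Lemma~\ref{l.1d}, w.h.p.\ every run has energy at most $r/10$. The gradient graph is connected within each run. It follows that $S$ is $r$-Lipschitz, that $\omega=1$ for $s>S(t)+r$, and that $\omega=0$ for $s<S(t)-r$. Also the $*$-components of $O$ have diameter at most $r$. In particular, the step is w.h.p.\ confined.

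The event $|y_+-G(n_+)|\le\nu\sqrt R$ has probability bounded below. So all these bounds persist when we condition on it and on confinement. The conditioned process converges to the Brownian motion conditioned to end in $[-\nu,\nu]$. As $\nu\to0$, this converges to the bridge.

\smallskip
\emph{Step 3: the field.}
Sample $y_+$ from this conditioned measure. Then sample $\psi_0$ from the SOS measure of Step~1, conditioned on confinement. By Steps 1 and 2, it satisfies (iii) and (iv).

Given $\omega$, the fields in the $*$-components of $U\setminus\bar\omega$ are independent. Consider the components on which $\omega\in\{0,1\}$. By \eqref{e.outermost}, w.h.p.\ all their outermost excitations have energy at most $r$. Let $\cD$ be the union of $O$ and the supports of these excitations. The supports are not $*$-adjacent to each other or to $O$, so (ii) holds.

It remains to arrange the Gibbs property. Let $\mathcal G$ be the event that every modification of $\psi_0$ inside $T_{2\eta}$ has a confined step. It depends only on the values off $T_{2\eta}$. On $\mathcal G$, the conditional law in $T_{2\eta}$ is exactly the SOS measure. Moreover, $\mathcal G$ holds w.h.p. Indeed, w.h.p.\ $\bar\omega\cap\Sigma\subset T_\eta$ and all other components of the gradient graph have diameter $O(r)$. After any modification, the part of the new step in $\Sigma$ then lies within distance $O(r)$ of $T_{2\eta}$.

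Let $\psi$ be obtained from $\psi_0$ by resampling in $T_{2\eta}$ from the SOS measure, and let $S$ be defined by its step. Then $\psi$ satisfies (i). Its law is at negligible total variation distance from that of $\psi_0$, so it also satisfies (ii)--(iv).
\end{proof}

\end{document}
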